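\documentclass[a4paper,twoside,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fe}{f_{\mathrm e}}
\newcommand{\fo}{f_{\mathrm o}}

\begin{document}

\title[Resurgence of the Lieb--Liniger and Gaudin--Yang energies]{Resurgence of the ground-state energies of\\ the Lieb--Liniger and Gaudin--Yang gases\\ at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive a resurgence relation for the integral equations of the Lieb--Liniger Bose gas and the attractive Gaudin--Yang Fermi gas, and we solve it near the origin by Whittaker functions with a variable parameter. This proves the weak-coupling expansions of the two ground-state energies to all orders and settles three conjectures about them. After normalisation, the coefficients are rational polynomials in the odd zeta values. The late coefficients grow factorially, as predicted by Mari\~no and Reis, and we determine their complete asymptotics. The exact energies are convergent sums of Borel-summed exponentially small corrections. We also give error bounds that are uniform in the order of truncation.
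\end{abstract}
\maketitle

\section{Introduction and main results}\label{section1}

In 1963, Lieb and Liniger \cite{LL} reduced the ground state of the one-dimensional Bose gas with repulsive $\delta$-interaction to a linear integral equation. Four years later, Gaudin \cite{Gaudin} and Yang \cite{Yang} solved the corresponding model for fermions of spin $\frac12$. Both equations can be written as
\begin{equation}\label{love}
\chi(\theta)-\frac{(-1)^{2\nu}}{\pi}\int_{-B}^{B}\frac{\chi(\theta')}{1+(\theta-\theta')^2}\,d\theta'=1,\qquad |\theta|\le B,
\end{equation}
where $\nu=0$ for the Bose gas and $\nu=\frac12$ for the attractive Fermi gas. The integral operator has norm less than $1$, so there is a unique solution, which is smooth and even. Put $\mu_j=\int_{-B}^B\theta^j\chi(\theta)\,d\theta$. The dimensionless coupling $\gamma$ and energy $E$ are defined by
\begin{equation}\label{defE}
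\gamma=\frac{2\pi}{\mu_0},\quad E=\gamma^2\frac{\mu_2}{\mu_0}\quad(\nu=0),\qquad\quad
\gamma=\frac{\pi}{2\mu_0},\quad E=\gamma^2\frac{\mu_2}{\mu_0}-\frac{\gamma^2}{4}\quad\left(\nu=\tfrac12\right).
\end{equation}
As $B\to+\infty$, $\gamma$ decreases to $0$ and the kernel becomes singular on the scale of the interval. The expansions accepted in the physics literature are
\begin{align}
E&\sim\gamma-\frac{4}{3\pi}\gamma^{3/2}+\left(\frac16-\frac1{\pi^2}\right)\gamma^2+\frac{3\zeta(3)-4}{8\pi^3}\gamma^{5/2}+\cdots&&(\nu=0),\label{bose}\\
E&\sim\frac{\pi^2}{12}-\frac{\gamma}{2}-\frac{\gamma^2}{12}-\frac{\zeta(3)}{\pi^4}\gamma^3+\cdots&&\left(\nu=\tfrac12\right).\label{fermi}
\end{align}
The first two terms of \eqref{bose} appear in \cite{LL}, and Hutson \cite{Hutson} gave a rigorous two-term analysis of \eqref{love} in its electrostatic interpretation. The third term is due to Popov \cite{Popov} and was re-derived by Tracy and Widom \cite{TW1}, who also established \eqref{fermi} up to the order $\gamma^2$ \cite{TW2}. Further coefficients were identified numerically by Prolhac \cite{Prolhac} and Ristivojevic \cite{Rist}. Mari\~no and Reis \cite{MR1} computed many more by the formal matching method of Volin \cite{Volin}. For a survey, see \cite{FLM}. As far as we know, the existence of the expansions to all orders has not been proved.

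Three conjectures have come out of this work.
\begin{enumerate}
\item[(i)] Apart from the coefficient of $\gamma^2$, and up to a power of $\pi$, each coefficient is a rational polynomial in $\zeta(3),\zeta(5),\ldots$. This pattern was observed in \cite{Prolhac,Rist,MR1}.
\item[(ii)] The series diverge factorially, on the scales $e^{-8\pi/\sqrt\gamma}$ and $e^{-\pi^2/\gamma}$ respectively. Mari\~no and Reis \cite{MR1,MR2} found this numerically, and related the second scale to the superconducting gap.
\item[(iii)] The exact energy is recovered by lateral Borel summation of a series in powers of these exponentials. Such series were constructed formally by the Wiener--Hopf method in \cite{MMR,Reis,BBV}, and in full for the Bose gas by Bajnok, Balog, Heged\H us and Vona \cite{BBHV2}. In those papers the identification with the exact solution is supported by numerical tests.
\end{enumerate}

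We prove the expansions and all three conjectures. The method follows the treatment of the Hankel functions by Nemes \cite{Nemes}, which rests on the work of Berry and Howls \cite{BH}: one finds an exact relation in which a function reappears in its own remainder, and deduces from it the error bounds, the late terms and the exponentially small corrections. For \eqref{love}, the relation is \eqref{resX} below. The new observation is that Whittaker functions satisfy the same relation when their first parameter is taken proportional to their argument.

Several other ingredients are borrowed. The parameter that removes the logarithms is a running coupling of the kind used in \cite{BBHV1}. Rotating the Wiener--Hopf contour off the poles comes from \cite{MMR,BBV}. Matching to an exact local solution is the method of Deift and Zhou \cite{DZ}, and confluent hypergeometric local solutions with variable parameters occur, for example, in \cite{KKMST}.

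To treat the two gases together, we put $A=1-\nu$ and define $u$ and $F(u)$ by
\begin{equation}\label{defF}
u=\frac{\sqrt\gamma}{8\pi},\quad E=\frac{\gamma^2}{6}+\gamma F(u)\quad(\nu=0),\qquad\quad
u=\frac{\gamma}{2\pi^2},\quad E=-\frac{\gamma^2}{12}+\frac{\pi^2}{12}F(u)\quad\left(\nu=\tfrac12\right).
\end{equation}
A number has \emph{weight at most $k$} if it is a rational linear combination of products $\zeta(k_1)\cdots\zeta(k_j)$, $j\ge0$, with odd $k_i\ge3$ and $k_1+\cdots+k_j\le k$. The first theorem gives the expansions and proves (i).

\begin{theorem}\label{thm1}
As $u\to0+$, we have $F(u)\sim\sum_{k=0}^\infty c_ku^k$, where $c_k$ has weight at most $k$. The coefficients are generated by \eqref{rec} and \eqref{lagrange}, and $c_0,\ldots,c_3$ are
\[
1,\ -\tfrac{32}{3},\ -64,\ 192\zeta(3)-256\quad(\nu=0),\qquad\quad 1,\ -12,\ 0,\ -96\zeta(3)\quad\left(\nu=\tfrac12\right).
\]
\end{theorem}

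The second theorem proves (ii) and bounds the remainder.

\begin{theorem}\label{thm2}
There are constants $d_0,d_1,\ldots$, with $d_0=512/(\pi e^4)$ for $\nu=0$ and $d_0=24/\pi$ for $\nu=\frac12$, such that for every fixed $J\geq1$,
\begin{equation}\label{late}
c_k=-\sum_{j=0}^{J-1}d_j\frac{\Gamma(k-2\nu-j)}{A^{k-2\nu-j}}+\Ord_J\left(\frac{\Gamma(k-2\nu-J)}{A^k}\right)
\end{equation}
as $k\to+\infty$. Moreover, there are $C,u_0>0$ such that for all $K\ge2$ and $0<u<u_0$,
\begin{equation}\label{bound}
\left|F(u)-\sum_{k=0}^{K-1}c_ku^k\right|\le C\sqrt K\,\Gamma(K-2\nu)\left(\frac uA\right)^K .
\end{equation}
\end{theorem}

Thus the coefficient of $\gamma^{1+k/2}$ in \eqref{bose} and that of $\gamma^k$ in \eqref{fermi} are asymptotic to
\[
-\frac{512}{\pi e^4}\frac{(k-1)!}{(8\pi)^k}\qquad\text{and}\qquad-\frac{(k-2)!}{\pi^{2k-1}},
\]
respectively. With $K=\lfloor A/u\rfloor$, the errors in $E$ are $\Ord(\gamma e^{-8\pi/\sqrt\gamma})$ and $\Ord(\gamma e^{-\pi^2/\gamma})$.

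A series $\sum a_ku^k$ is \emph{Borel summable in the direction $\vartheta$} if $\sum a_kv^k/k!$ converges near $0$ and continues, with at most exponential growth, to a sector around $\arg v=\vartheta$. Its Borel sum is $u^{-1}$ times the integral of this continuation against $e^{-v/u}$ along that ray. The third theorem proves (iii).

\begin{theorem}\label{thm3}
There are formal power series $\widehat F_n(u)$, $n\ge0$, beginning with
\[
\widehat F_0(u)=\sum_{k=0}^\infty c_ku^k,\qquad \widehat F_1(u)=\pi i\,u^2\sum_{j=0}^\infty d_ju^j,
\]
that are Borel summable in all directions $0<\vartheta<\pi$. Their Borel sums $F_n$ extend analytically to a common interval $0<u<u_0$, on which $|F_n(u)|\le C^{n+1}$ and
\begin{equation}\label{trans}
F(u)=\sum_{n=0}^\infty\left(u^{-2A}e^{-A/u}\right)^nF_n(u).
\end{equation}
The series $\widehat F_0$ is Borel summable in every direction except that of the positive real axis.
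\end{theorem}

Section \ref{section2} contains the resurgence formulas on which the three theorems depend. We prove Theorem \ref{thm1} and evaluate $d_0$ in Section \ref{section3}. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{section4} and \ref{section5}, and Section \ref{section6} is a short discussion. Two elementary estimates are left to Appendix \ref{appendixa}. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Proofs of the resurgence formulas}\label{section2}

\subsection{The Wiener--Hopf function}
Let $B$ be large, and let $t$ be the small positive solution of
\begin{equation}\label{deft}
4\pi B+2=\frac1t+2\log t-\log\lambda,\qquad\lambda=16^{1-4\nu}.
\end{equation}
Throughout, $x$ stands for $z/t$. Put
\[
\Phi(z)=\int_{-B}^Be^{2\pi z\theta}\chi(\theta)\,d\theta,\qquad
g(z)=\frac{z^{\nu-\frac12}}{\sqrt{2\pi}}\,\Gamma(1-\nu+z)\,\lambda^{-z/2}x^{-z}e^{x/2}.
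\]
The function $g$ has no zeros or poles for $\Re z\ge0$, $z\neq0$. By Stirling's formula and \eqref{deft}, $e^{-2\pi Bz}g(z)\to1$ as $z\to\infty$ in this half-plane. The reflection formula gives
\begin{equation}\label{fact}
g(z)g(ze^{\mp\pi i})=\frac{1}{1-(-1)^{2\nu}e^{\pm2\pi iz}}=\frac12\pm\frac i2\cot\pi(z+\nu).
\end{equation}

Extend $\chi$ by zero, and let $\psi$ be its convolution with $(-1)^{2\nu}/(\pi(1+\theta^2))$. Since $\psi$ and $\psi'$ are integrable, the function $Y(z)=\int_0^\infty e^{-2\pi z\theta}\psi(B+\theta)\,d\theta$ is holomorphic for $\Re z>0$, continuous for $\Re z\geq0$, and $\Ord(1/z)$ at infinity. By \eqref{love}, $\chi-\psi$ equals $1$ on $[-B,B]$ and $-\psi$ elsewhere. Taking Fourier transforms, we find for imaginary $z\ne0$ that
\[
\left(1-(-1)^{2\nu}e^{-2\pi|z|}\right)\Phi(z)=-e^{-2\pi Bz}\left(\frac1{2\pi z}+Y(z)\right)-e^{2\pi Bz}\left(-\frac1{2\pi z}+Y(-z)\right).
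\]
For $\Re z\geq 0$, define
\[
X(z)=\frac{e^{-2\pi Bz}g(z)}{N}\left(\frac1{2\pi z}+Y(z)\right),\qquad N=\frac{(4t)^{\nu-\frac12}}{2\sqrt2\,\pi}.
\]
By \eqref{fact}, the Fourier identity becomes
\begin{equation}\label{Phi}
\Phi(z)=-N\left(g(z)X(ze^{\mp\pi i})+g(ze^{\mp\pi i})X(z)\right),\qquad\arg z=\pm\tfrac\pi2 .
\end{equation}
Solving for the reflected value, we obtain
\begin{equation}\label{cont}
X(ze^{\pm\pi i})=H(z)\pm iV(z)X(z),\qquad H=-\frac{\Phi}{Ng}-\frac{X}{2g^2},
\end{equation}
where
\begin{equation}\label{defV}
V(z)=\frac{\cot\pi(z+\nu)}{2g(z)^2}=\cos\pi(z+\nu)\,\frac{\Gamma(1-\nu-z)}{\Gamma(1-\nu+z)}\,\lambda^zx^{2z}e^{-x}.
\end{equation}
The function $H$ is holomorphic for $\Re z>0$, and an integration by parts in $\Phi$ shows that it is $\Ord(1/z)$ at infinity. By Morera's theorem, \eqref{cont} continues $X$ meromorphically to $|\arg z|<\frac{3\pi}2$, with poles only on $\arg z=\pm\pi$ and none for $0<|z|<\frac12$. Subtracting the two formulas in \eqref{cont} gives the resurgence relation
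\begin{equation}\label{resX}
X(ze^{\pi i})-X(ze^{-\pi i})=2iV(z)X(z).
\end{equation}
It also follows from \eqref{cont} that $X=\Ord(1/z)$ at infinity for $|\arg z|\le\frac{3\pi}4$, and that $X=\Ord(z^{\nu-3/2})$ at the origin for $|\arg z|\le\pi$. From the definition, as $z\to0+$,
\begin{equation}\label{X0}
X(z)\sim\frac{2}{z\sqrt{\pi x}}\quad(\nu=0),\qquad\quad X(z)\sim\frac1z\quad\left(\nu=\tfrac12\right).
\end{equation}

The poles of $V$ are simple and lie at $z_m=m-\nu$, $m\ge1$; note that $z_1=A$. We have $-2i\operatorname{Res}_{z_m}V=\rho_m(\omega(t))$, where
\begin{equation}\label{defrho}
\rho_m(\omega)=-2ir_m\omega^{z_m/A},\qquad r_m=\frac{\lambda^{z_m}z_m^{2z_m}}{(m-1)!\,(m-2\nu)!},\qquad\omega(t)=t^{-2A}e^{-A/t}.
\end{equation}
The exponents $z_m/A$ are increasing positive integers, and $r_m\le C^m$.

\subsection{Whittaker functions with a variable parameter}
Let $U$ be Kummer's function, and let $W_{z,\nu}$ and $M_{z,\nu}$ be the Whittaker functions \cite[Chapter 13]{NIST}. With $b=\frac12-\nu-z$, put
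\[
p(z)=x^bU(b,1-2\nu,x),\qquad q(z)=p(z)+2b\,x^bU(b+1,2-2\nu,x).
\]
Treating $z$ and $x$ as independent for the moment, we have
\[
W_{z,\nu}(x)=e^{-x/2}x^zp,\qquad\mathcal DW_{z,\nu}(x)=e^{-x/2}x^zq,\qquad\mathcal D=-2x^{\frac12-\nu}\partial_x\,x^{\nu-\frac12}.
\]
Write $\Gamma_\pm=\Gamma(\frac12+\nu\pm z)$ and $y=x^{\nu-1/2}M_{z,\nu}(x)$, and let $y'=\partial_xy$. The connection formula \cite[13.14.32]{NIST} and its image under $\mathcal D$, which changes sign with $x$, read
\begin{equation}\label{conn}
\begin{split}
x^{\frac12-\nu}y&=\frac{e^{\pm(z-\nu-\frac12)\pi i}}{\Gamma_+}e^{-x/2}x^zp(z)+\frac{e^{x/2}x^{-z}}{\Gamma_-}p(ze^{\pm\pi i}),\\
-2x^{\frac12-\nu}y'&=\frac{e^{\pm(z-\nu-\frac12)\pi i}}{\Gamma_+}e^{-x/2}x^zq(z)-\frac{e^{x/2}x^{-z}}{\Gamma_-}q(ze^{\pm\pi i}).
\end{split}
\end{equation}
The point is that on the line $x=z/t$, a rotation of $z$ changes the signs of the argument and the parameter together.

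Let $(P,Q)=(p,q)$ if $\nu=0$, and $(P,Q)=(q,p)$ if $\nu=\frac12$. Subtracting the two versions of each formula in \eqref{conn}, we obtain
\begin{equation}\label{resP}
P(ze^{\pi i})-P(ze^{-\pi i})=2iV_0(z)P(z),\qquad Q(ze^{\pi i})-Q(ze^{-\pi i})=-2iV_0(z)Q(z),
\end{equation}
where $V_0(z)=\cos\pi(z+\nu)(\Gamma_-/\Gamma_+)x^{2z}e^{-x}$. The Wronskian \cite[13.14.30]{NIST} gives
\begin{equation}\label{wron}
P(z)Q(ze^{\pm\pi i})+Q(z)P(ze^{\pm\pi i})=2 .
\end{equation}
By \cite[\S13.2(iii)]{NIST}, as $z\to0$ with $t$ fixed and $\arg z$ bounded,
\begin{equation}\label{P0}
P\sim-\sqrt{x/\pi}\,\log x,\quad Q\sim\frac2{\sqrt{\pi x}}\quad(\nu=0),\qquad\quad P,Q\to1\quad\left(\nu=\tfrac12\right).
\end{equation}
By \cite[\S13.7]{NIST}, as $x\to\infty$ in $|\arg x|\le\frac{3\pi}2-\delta$, uniformly for bounded $z$,
\begin{equation}\label{Pinf}
p\sim\sum_{n=0}^\infty\frac{(b)_n(b+2\nu)_n}{n!\,(-x)^n},\qquad q-p\sim-2\sum_{n=1}^\infty\frac{(b)_n(b+2\nu)_{n-1}}{(n-1)!\,(-x)^n}.
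\end{equation}

The weights $V$ and $V_0$ differ by a factor that is analytic at the origin and independent of $t$. Indeed, the Taylor series of $\log\Gamma$ at $1$ and at $\frac12$ show that for $|z|<\frac12$,
\begin{equation}\label{eta}
V(z)=\frac{\eta(-z)}{\eta(z)}V_0(z),\qquad\eta(z)=\exp\Biggl((-1)^{2\nu}\sum_{k\ge3,\ k\text{ odd}}\frac{2^k-2}{k}\zeta(k)z^k\Biggr).
\end{equation}
The constant $\lambda$ was chosen to cancel the linear term. We denote the even and odd parts of a function $f$ by $\fe$ and $\fo$.

\begin{lemma}\label{local}
There is a function $f(z)=z^{-1}+s_0+s_1z+s_2z^2+\cdots$, holomorphic for $0<|z|<\frac12$, such that $X=\eta\,(\fe P+\fo Q)$.
\end{lemma}

\begin{proof}
By \eqref{resX} and \eqref{eta}, $Z=X/\eta$ satisfies the same relation as $P$ in \eqref{resP}. For $-\frac\pi2<\arg z<\frac{3\pi}{2}$, put
\[
\fe(z)=\tfrac12\left(Z(z)Q(ze^{-\pi i})+Z(ze^{-\pi i})Q(z)\right),\qquad
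\fo(z)=\tfrac12\left(Z(z)P(ze^{-\pi i})-Z(ze^{-\pi i})P(z)\right).
\]
Then $Z=\fe P+\fo Q$ by \eqref{wron}. By \eqref{resP}, $\fe(ze^{\pi i})=\fe(z)$ and $\fo(ze^{\pi i})=-\fo(z)$, so both functions are single-valued.

Our bounds at the origin give $\fo=\Ord(z^{-1}\log z)$, so $\fo$ has at most a simple pole. They also give $\fe=\Ord(z^{-2})$ for $\nu=0$ and $\fe=\Ord(z^{-1})$ for $\nu=\frac12$. In the first case, a double pole of $\fe$ would produce a term $z^{-3/2}\log z$ in $X$, contrary to \eqref{X0}. Hence $\fe$ is regular in both cases. Comparison of \eqref{X0} with \eqref{P0} shows that the residue of $\fo$ is $1$.
\end{proof}

\subsection{The energy in terms of $s_0$, $s_1$ and $s_2$}
From \eqref{defV}, \eqref{eta} and the reflection formula,
\[
g(z)\eta(-z)=\left(\frac{\pi z}{\sin2\pi z}\right)^{1/2}\frac{z^{\nu-\frac12}x^{-z}e^{x/2}}{\Gamma_-}.
\]
We insert this and Lemma \ref{local} into \eqref{Phi} with $\arg z=\frac\pi2$, and use \eqref{conn} with the lower signs. This gives
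\begin{equation}\label{Phi2}
\Phi(z)=\left(\frac{2\pi z}{\sin2\pi z}\right)^{1/2}\times\begin{cases}(2\fo y'-\fe y)/(8\pi t)&\text{if }\nu=0,\\ (\fo y-2\fe y')/(4\pi)&\text{if }\nu=\frac12.\end{cases}
\end{equation}
The function $y=x^{2\nu}(1+\cdots)$ solves $xy''+(1-2\nu)y'=(x/4-z)y$. Putting $z=tx$ after the differentiation, we find for $\nu=0$ that
\[
y=1+\left(\tfrac1{16}-t\right)x^2+\cdots,\qquad y'=\left(\tfrac18-t\right)x+\left(\tfrac1{256}-\tfrac5{48}t+\tfrac12t^2\right)x^3+\cdots,
\]
and for $\nu=\frac12$ that
\[
y=x+\left(\tfrac1{24}-\tfrac12t\right)x^3+\cdots,\qquad y'=1+\left(\tfrac18-t\right)x^2+\cdots.
\]
We now compare \eqref{Phi2} with $\Phi(z)=\mu_0+\frac12\mu_2(2\pi z)^2+\cdots$. For $\nu=0$,
\begin{equation}\label{DTB}
\begin{gathered}
\mu_0=\frac{D}{32\pi t^2},\qquad\mu_2=\frac{\mu_0}6+\frac{T}{2048\pi^3t^4},\qquad D=1-8t-4ts_0,\\
T=1-\tfrac{80}3t+128t^2-8t(1-16t)s_0+32t^2(1-8t)s_1-128t^3s_2 .
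\end{gathered}
\end{equation}
For $\nu=\frac12$,
\begin{equation}\label{DTF}
\begin{gathered}
\mu_0=\frac{D}{4\pi t},\qquad\mu_2=\frac{\mu_0}6+\frac{T}{192\pi^3t^3},\qquad D=1-2ts_0,\\
T=1-12t-6t(1-8t)s_0+24t^2s_1-48t^3s_2 .
\end{gathered}
\end{equation}
The terms $\mu_0/6$ come from the square root in \eqref{Phi2}. In both cases, \eqref{defE} and \eqref{defF} become
\begin{equation}\label{param}
u=t\,D^{-\frac12-\nu},\qquad F=T\,D^{-2-2\nu}.
\end{equation}

\subsection{An integral equation for complex $t$}
Fix $0<\delta<\frac\pi{12}$. Implied constants may depend on $\delta$. For small complex $t$, call an angle $\alpha$ \emph{admissible} if
\[
\operatorname{dist}(\alpha,\pi\mathbb Z)\ge\delta\qquad\text{and}\qquad|\alpha-\arg t|\le\tfrac\pi2-\delta .
\]
Let $\TT$ be the positively oriented circle $|z|=\frac14$, and let $\Lambda_\alpha$ be the ray $e^{i\alpha}[\frac14,\infty)$. We define $V$ by the last expression in \eqref{defV}, with $|\arg x|<\frac\pi2$. For $f\in L^2(\TT)$, put
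\[
\KK_\alpha f=\eta\left(\fe\,(P-1)+\fo\,(Q-1)\right),
\]
where $P$ and $Q$ are evaluated with $|\arg z-\alpha|<\pi$ and $\arg x=\arg z-\arg t$. By \eqref{Pinf}, $\KK_\alpha$ has norm $\Ord(t)$.

Let $\alpha<\alpha'$ be admissible. Then $\KK_\alpha f$ and $\KK_{\alpha'}f$ agree except at the points $-w$ with $\alpha<\arg w<\alpha'$. At those points, by \eqref{resP} and \eqref{eta},
\begin{equation}\label{branch}
(\KK_{\alpha'}f-\KK_\alpha f)(-w)=2iV(w)\,(\eta f+\KK_\alpha f)(w).
\end{equation}

For a pair $(f,X)$, define
\[
\CC_\alpha(z)=\frac1{2\pi i}\oint_\TT\frac{\KK_\alpha f(w)}{z-w}\,dw-\frac1\pi\int_{\Lambda_\alpha}\frac{V(w)X(w)}{z+w}\,dw .
\]
With a parameter $0\le\sigma\le1$ and an \emph{independent} complex variable $\omega$, we consider the system
\begin{equation}\label{system}
\frac1z+\CC_\alpha(z)+\sigma\sum_{m=1}^\infty\frac{\rho_m(\omega)X(z_m)}{z+z_m}=\begin{cases}\eta(z)f(z)&\text{if }|z|<\frac14,\\ X(z)&\text{if }|z|>\frac14.\end{cases}
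\end{equation}
The unknowns are the inner boundary values of $f$ in $L^2(\TT)$, the restriction of $X$ in $L^2(\Lambda_\alpha)$, and the bounded sequence $X(z_m)$. The left-hand side then defines $f$ inside the circle and $X$ outside it, away from $-\Lambda_\alpha$ and the points $-z_m$. By Plemelj's formula, the outer boundary values of $X$ are $\eta f+\KK_\alpha f$.

\begin{lemma}\label{exist}
For sufficiently small $t$ and $\omega$, the system \eqref{system} has a unique solution. It is holomorphic in $(t,\omega)$ for fixed $\alpha$, and
\begin{equation}\label{first}
f=\frac1{z\eta}+\Ord(|t|+|\omega|)\ \text{ in }L^2(\TT),\qquad X(z_1)=\frac1A+\Ord(|t|+|\omega|).
\end{equation}
The functions $f$ belonging to two admissible angles differ by $\Ord(e^{-c/|t|})$.
\end{lemma}

\begin{proof}
The three terms following $1/z$ are Cauchy transforms of the densities $\KK_\alpha f$, $VX$ and $\sigma\rho_mX(z_m)$. Appendix \ref{appendixa} shows that these transforms are uniformly bounded from $L^2\times L^2\times\ell^1$ to the space of the unknowns, and that $V=\Ord(e^{-c/|t|})$ on $\Lambda_\alpha$. Also $\sum|\rho_m(\omega)|=\Ord(\omega)$. The system therefore has the form $(I-\mathcal T)h=h_0$ with $\|\mathcal T\|=\Ord(|t|+|\omega|)$, and the Neumann series proves all but the last assertion.

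If the integral over $\Lambda_\alpha$ is omitted, we get a closed system of the same form for $f$ and the $X(z_m)$. The true solution satisfies it with an error $\Ord(e^{-c/|t|})$. By \eqref{branch}, the closed systems for two admissible angles differ by an operator of norm $\Ord(e^{-c/|t|})$. The last assertion follows.
\end{proof}

\begin{lemma}\label{deform}
Let $\alpha<\alpha'$ be admissible, and let $\Sigma=\{w:|w|\ge\frac14,\ \alpha\le\arg w\le\alpha'\}$. Suppose that $X$ is holomorphic near $\Sigma\setminus\TT$, bounded at infinity and square-integrable on both rays, and that it has the $L^2$ boundary values $\eta f+\KK_\alpha f$ on $\Sigma\cap\TT$. Then, for $z\notin\TT$ and $-z\notin\Sigma$,
\[
\CC_\alpha(z)=\CC_{\alpha'}(z)+\sum_{z_m\in\Sigma}\frac{\rho_m(\omega(t))X(z_m)}{z+z_m}.
\]
\end{lemma}

\begin{proof}
By \eqref{branch}, $\CC_\alpha-\CC_{\alpha'}$ is the integral of $-V(w)X(w)/(\pi(z+w))$ over the positively oriented boundary of $\Sigma$. We close the contour by large arcs passing midway between the poles. These contribute nothing in the limit, by \eqref{Vbound}. The residue theorem and \eqref{defrho} give the result.
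\end{proof}

A solution of \eqref{system} for either angle satisfies these hypotheses, provided that $\omega=0$ or that $\Sigma$ avoids the negative real axis. By uniqueness, $f$ is therefore independent of $\alpha$ within each of the ranges $0<\pm\alpha<\pi$. We obtain two functions $f^\pm(t,\omega;\sigma)$, holomorphic for small $\omega$ and small $t$ with $|\arg t\mp\frac\pi2|<\pi-2\delta$. Their sectors overlap around the positive and the negative real axis.

When $\omega=0$, the unknowns $X(z_m)$ and the parameter $\sigma$ drop out. Since $V$ has no poles on the negative axis, Lemma \ref{deform} with $\alpha=\pi-\delta$, $\alpha'=\pi+\delta$ gives
\begin{equation}\label{left}
f^+(t,0)=f^-(te^{-2\pi i},0),\qquad|\arg t-\pi|<\tfrac\pi2-2\delta .
\end{equation}
The same lemma with $\alpha=-\delta$, $\alpha'=\delta$ gives
\begin{equation}\label{right}
f^-(t,0)=f^+(t,\omega(t);1),\qquad|\arg t|<\tfrac\pi2-2\delta .
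\end{equation}

\begin{lemma}\label{physical}
For small $t>0$, the function $f$ of Lemma \ref{local} equals $f^+(t,\omega(t);\frac12)$.
\end{lemma}

\begin{proof}
Apply Cauchy's formula to the Wiener--Hopf function $X$ in the domain $|z|>\frac14$, $|\arg z|<\frac{3\pi}4$. On the two boundary rays, substitute \eqref{cont}. The terms containing $V$ give
\[
-\frac1{2\pi}\left(\int_{\Lambda_{\pi/4}}+\int_{\Lambda_{-\pi/4}}\right)\frac{V(w)X(w)}{z+w}\,dw .
\]
By Cauchy's theorem, the terms containing $H$ can be moved to the arc $|\arg w|\le\frac\pi4$ of $\TT$. There $H(w)$ is the mean of $X(we^{\pi i})$ and $X(we^{-\pi i})$. Together with the boundary arc, these terms therefore give the integral over $\TT$ of
\[
\frac{1}{2\pi i}\,\frac{\eta f+\frac12(\KK_{\pi/4}f+\KK_{-\pi/4}f)}{z-w},
\]
by Lemma \ref{local}. The part containing $\eta f$ equals $1/z$ outside the circle and $1/z-\eta f$ inside it. The whole Cauchy integral equals $X$ in the domain and $0$ inside the circle. Hence $1/z+\frac12(\CC_{\pi/4}+\CC_{-\pi/4})$ equals $X$ in the domain and $\eta f$ inside the circle. By Lemma \ref{deform}, this is \eqref{system} with $\alpha=\frac\pi4$, $\sigma=\frac12$ and $\omega=\omega(t)$.
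\end{proof}

\subsection{Passage to the variable $u$}
Define $s_j$, $D$ and $T$ from $f^\pm$ as before. By \eqref{first}, $s_0=\Ord(|t|+|\omega|)$. We invert the first relation in \eqref{param} by putting
\[
t=\frac{u}{1+u\xi},\qquad\omega=\Omega\,(1+u\xi)^{2A}e^{-A\xi},
\]
where $\Omega$ is a new independent variable. The condition $\omega=\omega(t)$ then becomes $\Omega=\omega(u)$, and the relation to be inverted becomes
\begin{equation}\label{xi}
\xi=\frac{1-D^{\frac12+\nu}}{t}=\xi_0+\Ord(|t|+|\omega|),\qquad\xi_0=4-8\nu .
\end{equation}
For small $u$ and $\Omega$, the middle expression maps the disc $|\xi-\xi_0|\le1$ holomorphically into $|\xi-\xi_0|\le\frac14$. By Cauchy's estimate, it is a contraction of the smaller disc. So \eqref{xi} has a unique solution there, holomorphic in $(u,\Omega)$. Substituting it into $TD^{-2-2\nu}$ defines
\[
F^\pm(u,\Omega;\sigma)=F_0^\pm(u)+\sum_{n=1}^\infty F_n^\pm(u;\sigma)\,\Omega^n .
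\]

\begin{proposition}\label{main}
There is an $\varepsilon>0$ such that $F^\pm$ is holomorphic and bounded for $|\Omega|\le\varepsilon$, $0<|u|\le\varepsilon$ and $|\arg u\mp\frac\pi2|\le\pi-3\delta$. The coefficient $F^\pm_1$ is proportional to $\sigma$, and the following hold for small $u$.
\begin{enumerate}
\item[(a)] $F^+-F^-=\Ord(e^{-c/|u|})$ on both overlaps of the sectors, uniformly in $\Omega$.
\item[(b)] $F_0^+(u)=F_0^-(ue^{-2\pi i})$ for $|\arg u-\pi|\le\frac\pi2-3\delta$.
\item[(c)] $F_0^-(u)=F^+(u,\omega(u);1)$ for $|\arg u|\le\frac\pi2-3\delta$.
\item[(d)] $F(u)=F^+(u,\omega(u);\frac12)$ for $u>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Holomorphy and boundedness follow from the construction. The only term of the sum in \eqref{system} that is linear in $\omega$ is proportional to $\sigma$, which gives the statement about $F_1^\pm$.

By Lemma \ref{exist}, the two contractions \eqref{xi} differ by $\Ord(e^{-c/|u|})$ on the overlaps. So do their fixed points, and (a) follows. Parts (b), (c) and (d) follow from \eqref{left}, \eqref{right} and Lemma \ref{physical} respectively, by \eqref{param} and the uniqueness of the solution of \eqref{xi}.
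\end{proof}

We recall the Ramis--Sibuya theorem \cite{Balser,Loday}. Suppose that finitely many open sectors cover a punctured disc and carry bounded holomorphic functions whose differences on the overlaps are $\Ord(e^{-c/|u|})$. Then these functions have a common asymptotic power series of Gevrey order one: on closed subsectors, the remainder after $K$ terms is $\Ord(C^KK!\,|u|^K)$ uniformly in $K$. By (a) and Cauchy's formula in $\Omega$, the theorem applies to each pair $F_n^\pm$.

\section{Computation of the coefficients}\label{section3}

\subsection{Proof of Theorem \ref{thm1}}
By Proposition \ref{main}(d), $F(u)-F_0^+(u)$ is exponentially small, so we may take $\omega=0$. By \eqref{Pinf},
\[
P\sim1+\sum_{n\ge1}P_n(z)t^n,\qquad Q\sim1+\sum_{n\ge1}Q_n(z)t^n
\]
uniformly on $\TT$. Here $P_n$ and $Q_n$ are Laurent polynomials with rational coefficients and no powers below $z^{-n}$. Let $[\,\cdot\,]_+$ denote the projection on non-negative powers of $z$. The inner part of \eqref{system} reads
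\[
\eta f=z^{-1}-[\KK_\alpha f]_++\Ord(e^{-c/|t|}).
\]
Iteration gives an asymptotic expansion $f\sim\sum f^{(n)}t^n$ in $L^2(\TT)$, where
\begin{equation}\label{rec}
f^{(0)}=\frac1{z\eta},\qquad f^{(n)}=-\frac1\eta\sum_{l=1}^n\left[\eta\left(\fe^{(n-l)}P_l+\fo^{(n-l)}Q_l\right)\right]_+ .
\end{equation}
Hence $s_0$, $s_1$, $s_2$, $D$ and $T$ have asymptotic power series in $t$. By \eqref{param} and Lagrange's inversion formula, $F_0^+(u)\sim\sum c_ku^k$ with $c_0=1$ and
\begin{equation}\label{lagrange}
c_k=\frac1k\,[t^{k-1}]\left(D^{(\frac12+\nu)k}\,\frac{d}{dt}\frac{T}{D^{2+2\nu}}\right),\qquad k\ge1 .
\end{equation}

We claim that the coefficient of $z^j$ in $f^{(n)}$ has weight at most $n+j+1$. By \eqref{eta}, the coefficient of $z^j$ in $\eta^{\pm1}$ has weight at most $j$. This proves the claim for $n=0$, and shows that multiplication by $\eta^{\pm1}$ preserves a bound of this type. Multiplication by $P_l$ or $Q_l$ lowers exponents by at most $l$, so it raises the bound by at most $l$. The claim follows from \eqref{rec} by induction.

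Consequently, the coefficient of $t^k$ in $t^{j+1}s_j$ has weight at most $k$. By \eqref{DTB} and \eqref{DTF}, the same is true of $T$, of $D$ and of all rational powers of $D$. Formula \eqref{lagrange} now shows that $c_k$ has weight at most $k$.

It remains to compute the first terms. For $\nu=0$, we have $P_1=1-z-\frac1{4z}$ and $Q_1=\frac3{4z}-1-z$, and \eqref{rec} gives
\[
s_0=t+\Ord(t^2),\qquad s_1=-2\zeta(3)t+\Ord(t^2),\qquad s_2=-2\zeta(3)+\Ord(t).
\]
Therefore
\[
u=t+4t^2+26t^3+\cdots,\qquad F=1-\tfrac{32}3t-\tfrac{320}3t^2+\left(192\zeta(3)-\tfrac{3136}3\right)t^3+\cdots .
\]
For $\nu=\frac12$, we have $P_1=-1-z$ and $Q_1=1-z$. Then $s_0=t+\Ord(t^2)$, $s_1=\Ord(t^2)$ and $s_2=2\zeta(3)+\Ord(t)$, so that
\[
u=t+2t^3+\cdots,\qquad F=1-12t-(24+96\zeta(3))t^3+\cdots .
\]
In both cases the coefficient of $t^2$ in $s_0$ cancels from the displayed terms. Eliminating $t$ gives the stated values of $c_1$, $c_2$ and $c_3$. \qed

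\subsection{The first exponential correction}
Let a dot denote $\partial/\partial\omega$ at $\omega=0$, with $t$ fixed. Differentiating \eqref{system}, we see that $(\dot f,\dot X)$ solves the system for $\omega=0$ with $1/z$ replaced by $-2i\sigma r_1X(z_1)/(z+A)$. By the Neumann series and \eqref{first},
\[
\eta\dot f=-\frac{2i\sigma r_1}{A(z+A)}+\Ord(t).
\]
Hence $\dot s_1=2i\sigma r_1A^{-3}+\Ord(t)$, while $\dot s_0$ and $\dot s_2$ are bounded.

We have $T/D=1-\frac{56}3t+\Ord(t^2)$ for $\nu=0$, and $T/D=1-12t+\Ord(t^2)$ for $\nu=\frac12$. Differentiating \eqref{param} with the help of \eqref{DTB} and \eqref{DTF}, we find in both cases that
\[
\dot u=2t^2\dot s_0+\Ord(t^3),\qquad\dot F=t^2\left(2c_1\dot s_0+(32-16\nu)\dot s_1\right)+\Ord(t^3).
\]
By the chain rule,
\[
F_1^+(u;\sigma)=\left(\dot F-\frac{dF_0^+}{du}\,\dot u\right)(1+u\xi)^{2A}e^{-A\xi}.
\]
Since $dF_0^+/du=c_1+\Ord(u)$, the terms containing $\dot s_0$ cancel. We know from the Ramis--Sibuya theorem that $F_1^+$ has an asymptotic power series. It must therefore have the form
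\begin{equation}\label{F1}
F_1^+(u;\sigma)\sim2\pi i\sigma u^2\sum_{j=0}^\infty d_ju^j,\qquad d_0=\frac{(32-16\nu)\,r_1e^{-A\xi_0}}{\pi A^3}.
\end{equation}
This defines the $d_j$. For $\nu=0$ we have $r_1=16$ and $\xi_0=4$, so $d_0=512/(\pi e^4)$. For $\nu=\frac12$ we have $r_1=\frac18$ and $\xi_0=0$, so $d_0=24/\pi$.

\section{Asymptotics for the late coefficients and error bounds}\label{section4}

In this section we prove Theorem \ref{thm2}. By Proposition \ref{main}(b), $F_0^+$ continues to a bounded holomorphic function $F_0$ on $-\frac\pi4\le\arg u\le\frac{9\pi}4$, $0<|u|\le\varepsilon$. By part (c) and \eqref{F1}, its discontinuity satisfies
\begin{equation}\label{Delta}
\Delta(v):=F_0(v)-F_0(ve^{2\pi i})=-\sum_{n=1}^\infty\omega(v)^nF_n^+(v;1)\sim-2\pi i\,v^{2\nu}e^{-A/v}\sum_{j=0}^\infty d_jv^j
\end{equation}
as $v\to0$ in $|\arg v|\le\frac\pi4$.

Let $0\le\varphi\le\frac\pi4$, and let $\Gamma_\varphi$ be the arc $|v|=\varepsilon$, $-\varphi\le\arg v\le2\pi-\varphi$. We apply Cauchy's formula in the disc slit along $\arg v=-\varphi$, and expand $1/(v-u)$ as a finite geometric series. By the uniqueness of asymptotic expansions, the resulting coefficients are the $c_k$. Thus
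\begin{equation}\label{ck}
c_k=\frac1{2\pi i}\int_0^{\varepsilon e^{-i\varphi}}\frac{\Delta(v)}{v^{k+1}}\,dv+\frac1{2\pi i}\int_{\Gamma_\varphi}\frac{F_0(v)}{v^{k+1}}\,dv,
\end{equation}
and, for $u$ in the slit disc,
\begin{equation}\label{rem}
F_0(u)-\sum_{k=0}^{K-1}c_ku^k=\frac{u^K}{2\pi i}\int_0^{\varepsilon e^{-i\varphi}}\frac{\Delta(v)}{v^K(v-u)}\,dv+\frac{u^K}{2\pi i}\int_{\Gamma_\varphi}\frac{F_0(v)}{v^K(v-u)}\,dv .
\end{equation}

\subsection{The late coefficients}
Take $\varphi=0$ in \eqref{ck}. The second integral is $\Ord(\varepsilon^{-k})$. In the first, we substitute $J$ terms of \eqref{Delta} with their remainder, and extend the range to infinity at a cost of $\Ord_J(\varepsilon^{-k})$. Since
\[
\int_0^\infty v^{2\nu+j-k-1}e^{-A/v}\,dv=\frac{\Gamma(k-2\nu-j)}{A^{k-2\nu-j}},
\]
we obtain \eqref{late}.

\subsection{Error bounds}
Let $0<u<\varepsilon/2$ and $K\ge2$. As in \cite{Nemes}, we rotate the path by an angle depending on the order of truncation, here $\varphi=K^{-1/2}$. On the rotated ray, $|v-u|\ge|v|\sin\varphi$ and $|\Delta(v)|\le C|v|^{2\nu}e^{-A\cos\varphi/|v|}$. The first term in \eqref{rem} is therefore at most
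\[
\frac{C\,u^K\,\Gamma(K-2\nu)}{\sin\varphi\,(A\cos\varphi)^{K-2\nu}}=\Ord\left(\sqrt K\,\Gamma(K-2\nu)\left(\frac uA\right)^K\right).
\]
The second term is $\Ord((u/\varepsilon)^K)$, and so obeys the same bound.

Finally, Proposition \ref{main}(d) and \eqref{F1} give $F(u)-F_0(u)=\Ord(u^{2\nu}e^{-A/u})$. We apply the inequality $a^\kappa e^{-a}\le(\kappa/e)^\kappa\le C\sqrt\kappa\,\Gamma(\kappa)$ with $a=A/u$ and $\kappa=K-2\nu$. It shows that this difference also obeys the bound, for every $K\geq2$. This proves \eqref{bound}. \qed

\section{Exponentially improved expansions}\label{section5}

We now prove Theorem \ref{thm3}. Put $F_n(u)=F_n^+(u;\frac12)$, and let $\widehat F_n$ be its asymptotic series. The series $\widehat F_0$ and $\widehat F_1$ were identified in Section \ref{section3}. Since $F^+$ is bounded for $|\Omega|\le\varepsilon$, Cauchy's estimate gives $|F_n(u)|\le C\varepsilon^{-n}$. Proposition \ref{main}(d) is then the identity \eqref{trans}, and the series converges as soon as $\omega(u)<\varepsilon$.

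By Watson's theorem \cite{Balser,Loday}, a function with an expansion of Gevrey order one on a sector of opening greater than $\pi$ is the Borel sum of that expansion in the bisecting direction. The function $F_n$ has such an expansion on $|\arg u-\frac\pi2|<\pi-3\delta$, and $\delta$ can be taken arbitrarily small. Hence $F_n$ is the Borel sum of $\widehat F_n$ in every direction $0<\vartheta<\pi$.

By Proposition \ref{main}(b), the same argument applies to $F_0$ for all $0<\vartheta<2\pi$. By \eqref{late}, the series $\sum c_kv^k/k!$ has radius of convergence $A$, and its coefficients are eventually negative. By Pringsheim's theorem, it is singular at $v=A$. So $\widehat F_0$ is not Borel summable along the positive axis. \qed

\medskip
Physical values of the coupling thus lie on a Stokes line. The two lateral Borel sums of the perturbation series are $F_0^\pm$. Since $F_1^+$ is proportional to $\sigma$, parts (c) and (d) of Proposition \ref{main} give
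\[
F(u)=\tfrac12\left(F_0^+(u)+F_0^-(u)\right)+\Ord\left(u^{-4A}e^{-2A/u}\right),\qquad u\to0+ .
\]
The mean of the lateral sums therefore reproduces the energy up to the second exponential order.

\section{Discussion}\label{section6}

The three theorems all come from the relation \eqref{resX}. Its local solution by Whittaker functions explains the arithmetic of the coefficients. Transcendental numbers enter the recursion \eqref{rec} only through $\eta$, whose logarithm is an odd function. The exceptional term $\gamma^2/6$ comes from the even factor in \eqref{Phi2}. The divergence is caused by the first pole of $V$, and the remaining poles contribute to the higher terms of \eqref{trans}.

For $\nu=0$, \eqref{love} is also Love's equation for two coaxial conducting discs of radius $1$ at distance $1/B$. In Gaussian units, their capacitance is $\mu_0/(2\pi B)=D/(64\pi^2Bt^2)$ \cite{FLM}. Thus \eqref{deft} and \eqref{rec} give its asymptotic expansion to all orders. The first two terms are Kirchhoff's formula $\frac B4+\frac1{4\pi}(\log(16\pi B)-1)$, proved by Hutson \cite{Hutson}.

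We have not computed numerical values for $C$ and $u_0$, and we do not determine how far towards strong coupling \eqref{trans} converges. The integrable sigma models studied in \cite{Volin,MMR,BBV} have Wiener--Hopf factors of the same shape as $g$. We expect the method to apply to them, but we have not carried this out.

\appendix

\section{Auxiliary estimates}\label{appendixa}

We first show that for sufficiently small $t$,
\begin{equation}\label{Vbound}
|V(z)|\le e^{-c|x|}\quad\text{if}\quad|z|\ge\tfrac14,\quad|\arg x|\le\tfrac\pi2-\delta,\quad\min_m|z-z_m|\ge\tfrac14\sin\delta .
\end{equation}
Apply the reflection formula to $\Gamma(1-\nu-z)$ if $\Re z\ge0$, and to $\Gamma(1-\nu+z)$ if $\Re z\le0$. Stirling's formula then gives
\[
\left|\cos\pi(z+\nu)\frac{\Gamma(1-\nu-z)}{\Gamma(1-\nu+z)}\right|\le e^{C|z|}|z|^{-2\Re z}.
\]
Also $|x^{2z}|\le|z|^{2\Re z}\exp(2|z|\log(1/|t|)+\pi|z|)$. Therefore
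\[
|V(z)|\le\exp\left(-|z|\left(\frac{\sin\delta}{|t|}-2\log\frac1{|t|}-C\right)\right),
\]
which implies \eqref{Vbound}.

Next we justify the bounds used in Lemma \ref{exist}. The inner boundary value of the Cauchy integral over $\TT$ is, up to sign, an orthogonal projection in $L^2(\TT)$. If a radial ray meets $\TT$ at $w_0$, then for $z\in\TT$ and $w$ on the ray,
\[
|z-w|^2\ge|z-w_0|^2+|w-w_0|^2 .
\]
Hilbert's inequality shows that the Cauchy kernel is bounded from $L^2$ of either curve to $L^2$ of the other. The same inequality applies to $1/(z+w)$ for $z\in\Lambda_\alpha$ and $w\in\Lambda_{\alpha'}$, because $|z+w|\ge c(|z|+|w|)$ when both angles are admissible.

Finally, $|w+z_m|\ge|w|\sin\delta$ on $\Lambda_\alpha$, $|w\pm z_m|\ge\frac14$ on $\TT$, and $z_m+z_l\ge1$. Hence the functions $1/(w+z_m)$ are bounded in $L^2(\TT)$, in $L^2(\Lambda_\alpha)$ and on the points $z_l$, uniformly in $m$. By the Cauchy--Schwarz inequality, evaluation of the two integrals at $z_m$ is also uniformly bounded.

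\end{document}
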